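\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}
\nc{\Gr}{\on{Gr}}
\nc{\Hom}{\on{Hom}}
\nc{\RHom}{\on{RHom}}
\nc{\Sym}{\on{Sym}}
\nc{\Poinc}{\on{Poinc}}
\nc{\coeff}{\on{coeff}}
\nc{\FF}{{\mathbb F}}
\nc{\DD}{{\mathbb D}}
\nc{\bF}{{\mathbf F}}
\nc{\bO}{{\mathbf O}}
\nc{\sW}{{\mathsf W}}
\nc{\cB}{{\mathcal B}}
\nc{\cC}{{\mathcal C}}
\nc{\cE}{{\mathcal E}}
\nc{\cF}{{\mathcal F}}
\nc{\cG}{{\mathcal G}}
\nc{\cK}{{\mathcal K}}
\nc{\cL}{{\mathcal L}}
\nc{\cN}{{\mathcal N}}
\nc{\cQ}{{\mathcal Q}}
\nc{\cS}{{\mathcal S}}
\nc{\cT}{{\mathcal T}}
\nc{\cU}{{\mathcal U}}
\nc{\cW}{{\mathcal W}}
\nc{\cY}{{\mathcal Y}}
\nc{\Qb}{\overline{\mathcal Q}}

\title{Hecke eigensheaves for arbitrary local systems with modular coefficients}
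\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

\ssec{}

The aim of this paper is to remove the two hypotheses in the main theorem of
Gaitsgory's paper \cite{G}. Let $X$ be a smooth projective connected curve of
genus $g$ over an algebraically closed field $k$, let $\ell\neq\on{char}(k)$ be a
prime, and let $\bF$ be a local field of characteristic $\ell$. Write $\Bun_n$ for
the stack of rank $n$ bundles on $X$. The theorem reads as follows.

\begin{thm}[\cite{G}, Theorem 3.6] \label{old}
Suppose that $\ell\neq 2$ and that $E$ is an absolutely irreducible $\bF$-local
system of rank $n$ on $X$. Then $E$ is the eigenvalue of a cuspidal perverse Hecke
eigensheaf on $\Bun_n$ whose restriction to each connected component is irreducible.
\end{thm}

This is how de Jong's conjecture \cite{DJ} is proved in \cite{G} for odd $\ell$.
We will allow $\ell=2$, we will allow \emph{every} local system $E$, and we will
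allow coefficients in a ring, for instance a universal deformation ring. For
reducible $E$ the eigensheaf will be a complex with constructible cohomology,
bounded above.

\ssec{} \label{conventions}

Except in Theorem \ref{two}, we assume that $\on{char}(k)=p>0$ and $g\geq 2$.
A \emph{coefficient ring} $\Lambda$ is a complete Noetherian local ring with finite
residue field of characteristic $\ell$, or a local field of residue characteristic
$\ell$. We fix a non-trivial character $\psi:\FF_p\to\Lambda^\times$; one exists
after a finite unramified extension. Tate twists are trivialized.

For finite $\Lambda$ and a stack $\cY$, let $D(\cY)$ be the unbounded derived
$\infty$-category of \'etale sheaves of $\Lambda$-modules. The symbols $D^{\leq m}$,
$\tau^{\geq m}$ and $h^m$ refer to the perverse t-structure. Let $D^{\leq 0}_c(\cY)$
consist of the objects of $D^{\leq 0}(\cY)$ all of whose $h^m$ are constructible.
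For complete $\Lambda$ we take the limit of these categories over the finite
quotients of $\Lambda$, and for a local field we then invert the uniformizer, cf.\
\cite{Ek}. Hecke eigensheaves are defined as in \cite{G}, Sect.~2.7, using the
Satake equivalence \cite{MV,BR} and all representations of $GL_n$ on finite free
$\Lambda$-modules.

Let $\Omega$ be the canonical bundle, and let $\cQ$ be the stack of bundles with a
full flag whose successive quotients are identified with
$\Omega^{n-1},\dots,\Omega,{\mathcal O}$. The sum of the extension classes is a
function on $\cQ$. Let $\Psi$ be the pull-back of the Artin--Schreier sheaf under
this function, shifted to be perverse. Put $e=n^2(g-1)=\dim\Bun_n$ and
$$\Poinc=(\cQ\to\Bun_n)_!\Psi[-e],\qquad \coeff(\cS)=\RHom(\Poinc,\cS).$$
Thus $\coeff(\cS)$ is the first Whittaker coefficient of $\cS$.

\begin{thm} \label{main}
Let $\Lambda$ be a coefficient ring, with any $\ell\neq p$, and let $E$ be any
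$\Lambda$-local system of rank $n$ on $X$.

\smallskip
\noindent{\em (1)} There is a Hecke eigensheaf $\cS_E\in D_c^{\leq 0}(\Bun_n)$ with
eigenvalue $E$ such that
$$\coeff(\cS_E)\simeq\Lambda.$$
Its formation commutes with local homomorphisms of complete coefficient rings.

\smallskip
\noindent{\em (2)} If $\Lambda$ is a local field and $E$ is absolutely irreducible,
then $\cS_E$ is perverse, cuspidal, and irreducible on each connected component.
\end{thm}

For $\ell=2$, part (2) depends on the following statement, in which $k$ is arbitrary.

\begin{thm} \label{two}
Theorem \ref{old} holds for $\ell=2$.
\end{thm}

In particular, the deduction of de Jong's conjecture in \cite{G} needs no
restriction on $\ell\neq p$.

\ssec{}

With coefficients of characteristic $0$, eigensheaves for irreducible $E$ were
constructed in \cite{FGV,Ga}, following Drinfeld and Laumon, and we use that theorem.
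Reducible $\overline{\mathbb Q}_\ell$-local systems are covered, under assumptions on
$p$, by the categorical equivalence of Gaitsgory and Raskin \cite{GR}, which is
completed for other groups in \cite{OAI}. Those results come from the theory of
D-modules and concern coefficients of characteristic $0$; we do not use them. For
\'etale sheaves with coefficients of positive characteristic, Theorem \ref{old} is
the strongest published existence theorem that we know of.

We do not prove a categorical equivalence, and we do not treat $g\leq 1$ or groups
other than $GL_n$. We also do not decide for which reducible $E$ the complex $\cS_E$
is bounded.

\ssec{}

The paper is organized as follows.

Sect.~\ref{review} recalls the Whittaker functors of \cite{Ga} and the modular
Casselman--Shalika formula of \cite{BGMRR}.

In Sect.~\ref{construction} we define $\cS_E$ as a direct limit of averaging
functors applied to $\Poinc$. This is a form, special to $GL_n$, of Beilinson's
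spectral projector (cf.\ \cite{G}, Appendix B, and \cite{AGKRRV}). The Hecke property
is then formal. The difficulty is that such a limit could be zero, or could fail to
be constructible.

Sect.~\ref{nonvanishing} shows that it is not zero. We lift $E$ to an irreducible
local system in characteristic $0$ and observe that a certain obstruction lies in a
torsion-free group.

Sect.~\ref{constant} shows that the constant terms of an eigensheaf contribute to its
Fourier expansion only in very negative cohomological degrees. Here it helps that
the coefficients have characteristic $\ell$, since the proof uses Hecke functors
attached to Frobenius twists.

Sect.~\ref{end} deduces Theorem \ref{main}(1). The Appendix proves Theorems \ref{two}
and \ref{main}(2).

\section{Review of Whittaker categories} \label{review}

The assertions of this section are for $\Lambda=\FF$, a finite field.

\ssec{}

The \emph{level} of a rank $n$ bundle $M$ is $d=\deg M-n(n-1)(g-1)$, so that $\cQ$
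lies in level $0$. We write $N=d-e$, and regard $d$ and $N$ as locally constant
functions on any stack over $\Bun_n$.

Let $\Bun_n^{\geq a}$ be the open substack of bundles all of whose non-zero quotient
bundles have slope $\geq a$. This condition passes to extensions, to quotient
bundles, and to upper modifications $M\subset\widetilde M$. Fix a point $x_0\in X$.
We denote by $t$ the automorphism $M\mapsto M(x_0)$ of $\Bun_n$, and also the direct
image under it.

For $1\leq i\leq n$, let $\Qb_i$ classify bundles $M$ with non-zero maps
$$\kappa_b:\Omega^{(n-1)+\dots+(n-b)}\to\wedge^bM,\qquad b=1,\dots,i,$$
satisfying the Pl\"ucker relations. We have projections $\nu_i:\Qb_i\to\Qb_1$ and
$\pi:\Qb_1\to\Bun_n$. Put
$$\pi_\dagger=\pi_![N],\qquad \pi^\dagger=\pi^![-N],\qquad s=n(2g-2)+1.$$
Over $\Bun_n^{\geq s}$ the map $\pi$ is the complement of the zero section in a
vector bundle of rank $N>0$, so there $\pi^\dagger=\pi^*[N]$. Twisting by $s\cdot x_0$,
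we see that the fibers of $\pi$ over $\Bun_n^{\geq 0}$ have dimension $\leq N+sn$.
Over $\Bun_n^{\geq s}$ we say that a perverse sheaf \emph{descends} if it has the form
$\pi^\dagger\cL$ with $\cL$ perverse. This property passes to subquotients
(\cite{BBD}, 4.2.6).

\begin{lem} \label{descent}
Work over $\Bun_n^{\geq a}$ with $a\geq s$, and let $\Phi\in D^{\leq 0}(\Qb_1)$. Then
$\pi_\dagger\Phi\in D^{\leq 0}$, and the cone of the unit
$\Phi\to\pi^\dagger\pi_\dagger\Phi$ lies in $D^{\leq -1}$. If $h^{-b}(\Phi)$ descends
for all $b<m$, and $2N>m$, then this cone lies in $D^{\leq -m}$.
\end{lem}

\begin{proof}
The first two claims are \cite{BBD}, 4.2.4--4.2.6. The reduced homology of
${\mathbb A}^N-0$ sits in degree $2N-1$. So the cone of the unit lies in
$D^{\leq 1-2N}$ for a perverse sheaf that descends, and hence for $\tau^{>-m}\Phi$.
For $\tau^{\leq -m}\Phi$ it lies in $D^{\leq -m}$.
\end{proof}

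\ssec{}

A point of $\Qb_i$ determines subbundles $M_1\subset\dots\subset M_i\subset M$ and
divisors $D_b$ with $M_b/M_{b-1}=\Omega^{n-b}(D_b)$. It is called \emph{relevant} if
$0\leq D_1\leq\dots\leq D_i$.

For $i<n$, let $\cB_i$ classify $(M',\kappa_1,\dots,\kappa_i,M'')$, where $M'$ and
$M''$ are bundles of ranks $i$ and $n-i$ and the $\kappa_b$ are Pl\"ucker data for $M'$.
Let ${\mathfrak q}:\cE_i\to\cB_i$ be the stack of extensions of $M''$ by $M'$. The
pieces of $\cE_i$ with fixed $\deg M'$ and $\deg M''$ stratify $\Qb_i$.

Let $V$ be the standard representation of $GL_n$, and write $\cT_U$ for the Satake sheaf
of a representation $U$. Our convention is that $\cT_U$ is supported on upper
modifications when $U$ is polynomial. For such $U$ define an endofunctor $H'_U$ of
$D(\Qb_i)$ by integrating over upper modifications at $x_0$:
$$H'_U(\cG)_{(M,\kappa)}=R\Gamma\bigl(\{\widetilde M\supset M\},\,
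\cT_U\otimes\cG_{(\widetilde M,\kappa)}\bigr).$$
For example, $H'_{\det}=\iota^*$, where $\iota$ is the closed embedding
$(M,\kappa)\mapsto(M(x_0),\kappa)$. On $\Bun_n$ the same formula gives the Hecke
functor at $x_0$ of a representation of dimension $\dim U$, and
$H'_U\pi^*=\pi^*H'_U$.

\begin{thm}[\cite{Ga}, Sects.~4, 5, 7] \label{whit}
There are full stable subcategories $D^W(\Qb_i)\subset D(\Qb_i)$, closed under
truncation, and t-exact functors $\sW_i:D(\Qb_1)\to D^W(\Qb_i)$, with $\sW_1=\on{id}$,
having the following properties.

\smallskip
\noindent{\em (1)} On $D^W(\Qb_i)$ the functors $\nu_{i!}$ and $\nu_{i*}$ are fully
faithful, and are the left and right adjoints of $\sW_i$. The map
$\nu_{i!}\to\nu_{i*}$ becomes invertible after applying $\sW_i$.

\smallskip
\noindent{\em (2)} For $i<n$ there are a right t-exact functor
$Z_i:D(\Qb_1)\to D^W(\Qb_i)$ and an exact triangle
$\nu_{i+1,!}\sW_{i+1}\to\nu_{i!}\sW_i\to\nu_{i!}Z_i$. The $*$-restriction of
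$Z_i(\cG)$ to $\cE_i$ is a pull-back from $\cB_i$.

\smallskip
\noindent{\em (3)} The stalks of $Z_i(\cG)$ and $\sW_n(\cG)$ vanish at irrelevant
points. They vanish at a relevant point if $\cG$ vanishes over all bundles that have
a flag with the same successive quotients $M_b/M_{b-1}$ and $M/M_i$.

\smallskip
\noindent{\em (4)} The functors $\sW_i$ and $Z_i$ commute with $H'_U$ for every
polynomial $U$.
\end{thm}

These constructions work in every characteristic $\ell$, as noted in \cite{G},
Sect.~4.4 and Appendix A. Let us match the statement with \cite{Ga}. Allowing
$\kappa_{i+1}=0$ gives a stack $\Qb_{i+1,ex}$, which contains $\Qb_{i+1}$ as an open
substack with complement $\Qb_i$. Fourier transform is a t-exact equivalence
$D^W(\Qb_i)\simeq D^W(\Qb_{i+1,ex})$, whose inverse is both the $!$- and the
$*$-direct image. Then $\sW_{i+1}(\cG)$ and $Z_i(\cG)$ are the $*$-restrictions of the
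transform of $\sW_i(\cG)$ to the open and the closed part. On each stratum the
transform is an integral over the extensions of $M/M_i$ by $M_i/M_{i-1}$. This gives
(1)--(3). Property (4) is written in \cite{Ga} for $U=V$, and the reason for it is the
same for all $U$. The two composites of $H'_U$ with the direct image along
$\Qb_{i+1,ex}\to\Qb_i$ differ by an integral over points where $\kappa_{i+1}$ has a
pole and $\kappa_1$ does not, and a Whittaker sheaf vanishes at such points.

We abbreviate $\sW=\sW_n$ and $\nu=\nu_n$. By (1), on $D^W(\Qb_i)$ the functor
$\nu_{i!}$ is right t-exact and $\nu_{i*}$ is left t-exact.

\ssec{}

The divisor of $\kappa_n$ maps the level $d$ part of $\Qb_n$ to $X^{(d)}$. Fix
$D=\sum d_y\cdot y$. The relevant points over $D$ form strata
$j_\lambda:\cQ_\lambda\to\Qb_n$, indexed by families $\lambda=(\lambda_y)$ of
partitions of the $d_y$ into at most $n$ parts. Each $\cQ_\lambda$ is a quotient of an
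affine space by a unipotent group, and carries a perverse Artin--Schreier sheaf
$\psi_\lambda$ of rank one. Put $\Psi_\lambda=j_{\lambda!}\psi_\lambda$. For $D=0$ this
is the extension by zero of $\Psi$. It is clean, and we still call it $\Psi$.

The $!$-restriction of an object of $D^W(\Qb_n)$ to $\cQ_\lambda$ is a multiple of
$\psi_\lambda$, and it is zero on the other strata over $D$. So the functors
$\RHom(\Psi_\lambda,-)$ detect isomorphisms in $D^W(\Qb_n)$. For objects that are not
constructible one must let $D$ run over all geometric points of $X^{(d)}$. This is
harmless, since our constructions commute with extension of $k$.

For a polynomial representation $U$ of $\prod_yGL_n$ of multidegree $(d_y)$, let
$\cT_U\star\Psi$ be the direct image of the twisted product of $\cT_U$ and $\Psi$ under
the proper map $(M,\kappa,M\subset\widetilde M)\mapsto(\widetilde M,\kappa)$. Let
$\Delta_\lambda$ and $\nabla_\lambda$ be the Weyl and dual Weyl modules.

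\begin{thm} \label{CS}
We have $\cT_{\Delta_\lambda}\star\Psi\simeq j_{\lambda!}\psi_\lambda$ and
$\cT_{\nabla_\lambda}\star\Psi\simeq j_{\lambda*}\psi_\lambda$.
\end{thm}

As in \cite{FGV2}, the stalks of the first convolution are computed by the compactly
supported cohomology of the semi-infinite orbits $S_\mu$, for dominant $\mu$, with
coefficients in $\cT_{\Delta_\lambda}$ twisted by the Whittaker character. By
\cite{BGMRR}, Sect.~3, this cohomology is $\FF[-\langle2\rho,\lambda\rangle]$ for
$\mu=\lambda$ and zero otherwise. The second formula is Verdier dual to the first.

It follows that, whenever $U$ has a filtration by dual Weyl modules,
\begin{equation} \label{hom}
\RHom(\Psi_\lambda,\cT_U\star\Psi)=\Hom(\Delta_\lambda,U).
\end{equation}

\section{Construction of the eigensheaf} \label{construction}

In this section $\Lambda$ is finite. All constructions commute with change of rings,
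and so extend to the other coefficient rings by passing to the limit. For a local
field we first choose a lattice in $E$.

\ssec{}

Let $\Gr^d\to X^{(d)}$ classify upper modifications of length $d$ of the trivial
bundle. It is smooth and projective of dimension $nd$. For a smooth variety $S$, a
\emph{kernel} of degree $d$ over $S$ is a constructible complex of finite
Tor-dimension on $\Gr^d\times S$, equivariant for the group scheme of jets
(\cite{G}, Sect.~2.4). Convolution with a kernel $\cK$ is a functor
$\cK\star-:D(\Bun_n)\to D(\Bun_n\times S)$ that raises the level by $d$. Kernels act on
$D^W(\Qb_n)$ in the same way, compatibly with $(\pi\nu)_!$.

Call $\cK$ \emph{good} if its $!$-restriction to each closed fiber of
$\Gr^d\times S\to X^{(d)}\times S$ is $\cT_U$ for a $\Lambda$-free representation $U$.
We refer to $U$ as the fiber of $\cK$. The Verdier duals of good kernels lie in the
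heart of the relative perverse t-structure of \cite{HS}, for which restriction to
fibers is exact. This has three consequences. Good kernels have no negative Ext's, so
they form an ordinary category. A morphism between them is determined by its fibers.
Finally, a morphism whose fibers have free cokernels has a good cokernel, with the
expected fibers.

The convolution of good kernels is good, and its fiber at $D$ is the sum over
$D=D'+D''$ of the tensor products of the fibers.

A polynomial representation $U$ of degree $u$ gives a good kernel $\cT_{U,X}$ over $X$,
supported where $D=u\cdot y$, with fibers $U$. The Hecke functor is
$H_U=\cT_{U,X}\star-$. With this normalization, which differs from that of \cite{G} by
a shift, the eigen-condition is $H_U(\cS)\simeq\cS\boxtimes E^U[2]$. Here $E^U$ is the
local system associated with $E$ and $U$.

\ssec{}

Let $\cK_1$ be the good kernel on $\Gr^1$ with fibers $V\otimes E_y^*$. The symmetric
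group $\Sigma_d$ acts on $\cK_1^{\star d}$ by the commutativity constraint. Let $\cK_d$
be the coinvariants. This is a good kernel, with fibers
$$B_D=\bigotimes_y\Sym^{d_y}(V\otimes E_y^*),\qquad D=\sum d_y\cdot y.$$
We have maps $\cK_d\star\cK_{d'}\to\cK_{d+d'}$, given on fibers by multiplication.

\begin{lem} \label{laumon}
Over a finite field, $\cK_d[-d]$ is the Goresky--MacPherson extension of its restriction
to the locus of reduced divisors. Thus it is Laumon's sheaf for $E^*$, and its Verdier
dual is obtained by replacing $E$ with $E^*$.
\end{lem}

\begin{proof}
It suffices to show that the $*$-restrictions of $\cK_d[-2d]$ to the fibers are
perverse. Together with goodness, this gives the strict support and cosupport
inequalities over the non-reduced locus. The question is \'etale-local on $X^{(d)}$, so
we may take $E$ trivial. Let its rank be arbitrary for the moment.

Suppose that $E$ has rank one. The fiber of $\Gr^d$ over $d\cdot y$ is the Schubert
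variety of weight $(d,0,\dots,0)$. It has dimension $(n-1)d$ and is cut out by $d$
equations, so its shifted constant sheaf is perverse. This sheaf has no quotient
supported on the boundary. It is therefore a quotient of $\cT_\Delta$, where
$\Delta=(V^{\otimes d})^{\Sigma_d}$ is the Weyl module. It also maps, by adjunction, to
$\cT_{V^{\otimes d}}$. The composite is an isomorphism on the open orbit, so it is the
inclusion $\Delta\subset V^{\otimes d}$. Hence the shifted constant sheaf is
$\cT_\Delta$. It follows that the adjunction map
$\FF[(n-1)d]\to\DD(\cK_1^{\star d})$ identifies $\FF[(n-1)d]$ with $\DD\cK_d$.

For trivial $E$ of any rank, $\cK_d[-d]$ is a direct sum of convolutions of such
kernels. It is therefore a sum of proper direct images of $\FF[nd]$ from smooth
varieties of dimension $nd$, and is self-dual. So $\cK_d[-2d]\simeq\DD\cK_d$, whose
$*$-restrictions to the fibers are perverse.
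\end{proof}

Perversity of the two kinds of restrictions passes from the residue field to a
discrete valuation ring and to its fraction field. So $\cK_d[-d]$ is Laumon's sheaf
over local fields too.

\ssec{}

The algebra $\Sym(V\otimes E_y^*)$ consists of the functions on $\Hom(V,E_y)$. If $U$
is polynomial of degree $u$, a linear map $V\to E_y$ induces a map $U\to E^U_y$. We get
a map $U\to\Sym^u(V\otimes E_y^*)\otimes E_y^U$, and it gives an isomorphism
\begin{equation} \label{matrix}
(E_y^U)^*\simeq\Hom_{GL_n}\bigl(U,\Sym^u(V\otimes E_y^*)\bigr).
\end{equation}
Letting $y$ vary and then multiplying, we obtain morphisms of good kernels over $X$,
$$\mu_U:\cT_{U,X}\star\cK_d\to\cK_{d+u}\boxtimes E^U[2].$$
They are natural in $U$. Their iterates over powers of $X$ are compatible with
permutations and with restriction to diagonals. Indeed, these identities can be checked
on fibers, where they say that the symmetric algebra is commutative and associative.

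Trivialize $\det E_{x_0}$. The restriction of $\mu_{\det}$ to $x_0$ is a map
$\delta:\cT_{\det,x_0}\star\cK_d\to\cK_{d+n}$. For the same reason, it commutes with the
$\mu_U$ and with multiplication. The kernel $\cT_{\det,x_0}$ acts on $D(\Bun_n)$ as $t$.
Define
$$\cF_d=\cK_d\star\Poinc,\qquad
\cS_E=\bigoplus_{d\in{\mathbb Z}}\ \varinjlim_a\ t^{-a}\cF_{d+an},$$
with transition maps $\delta$. The summand indexed by $d$ lives in level $d$.

The identities above hold in an ordinary category, so they pass to the limit with all
their coherences. We obtain maps
$$\alpha_U:H_U(\cS_E)\to\cS_E\boxtimes E^U[2],\qquad \cK_d\star\cS_E\to\cS_E,$$
and the $\alpha_U$ satisfy the two compatibilities in the definition of a Hecke
eigensheaf.

\begin{prop} \label{eigen}
The maps $\alpha_U$ are isomorphisms, and extend to a structure of Hecke eigensheaf on
$\cS_E$.
\end{prop}

\begin{proof}
First take $U=\det$. By d\'evissage we may assume that $\Lambda$ is a field. Over $x_0$
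the map $\alpha_{\det}$ is the shift of the inductive system, so it is an isomorphism.
The object $H_{\det}(\cS_E)$ is the pull-back of $\cS_E$ under $(M,y)\mapsto M(-y)$,
which is smooth with connected fibers. So every subquotient of its perverse cohomology
is again such a pull-back. Likewise, every subquotient of the cohomology of
$\cS_E\boxtimes\det E$ has the form $\cL\boxtimes\det E[1]$. On perverse sheaves of
either kind, restriction to $x_0$ is conservative and is exact up to a fixed shift.
Hence the kernel and cokernel of each $h^b(\alpha_{\det})$ vanish.

Every representation becomes polynomial after a twist by a power of $\det$. Since
$\alpha_{\det}$ is invertible, $\alpha$ extends uniquely to a natural and multiplicative
system of maps for all $U$, with the same compatibilities. Working relative to $X$,
consider the composite
$$\cS_E\otimes E^U\to H_UH_{U^*}(\cS_E)\otimes E^U\xrightarrow{\alpha_{U^*}}
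H_U(\cS_E)\otimes E^{U^*}\otimes E^U\to H_U(\cS_E).$$
It is a two-sided inverse to $\alpha_U$, by naturality of $\alpha$ for the evaluation and
coevaluation maps of $U$.
\end{proof}

\ssec{}

Put $\cW_d=\cK_d\star\Psi[-d]\in D^W(\Qb_n)$ and $\Phi_d=\nu_!\cW_d$. Then
$$\cF_d=\pi_\dagger\Phi_d.$$
By Lemma \ref{laumon}, over a field $\Phi_d$ is the complex on $\Qb_1=\Bun'_n$ that is
built from Laumon's sheaf in \cite{FGV} and in \cite{G}, Sect.~3.10.

\begin{lem} \label{Wd}
Let $\Lambda$ be a finite field.

\smallskip
\noindent{\em (1)} $\cW_d$ is perverse, and $\cS_E\in D^{\leq 0}(\Bun_n)$.

\smallskip
\noindent{\em (2)} For $\lambda$ of total degree $d$ we have
$\RHom(\Psi_\lambda,\cW_d[d])=(E^{\Delta_\lambda})^*$, where
$E^{\Delta_\lambda}=\bigotimes_yE_y^{\Delta_{\lambda_y}}$.

\smallskip
\noindent{\em (3)} $\iota^*\cW_{d+n}\simeq\cW_d[n]$.
\end{lem}

\begin{proof}
Each $B_D$ is a sum of tensor products of symmetric powers of $V$, so it has a filtration
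by dual Weyl modules (\cite{Ja}, II.4.21). Thus (2) follows from \eqref{hom} and
\eqref{matrix}.

By Theorem \ref{CS}, the $!$-restrictions of $\cK_d\star\Psi$ to the fibers over $X^{(d)}$
lie in $D^{\geq 0}$. Hence $\cW_d\in D^{\geq 0}$. By Lemma \ref{laumon}, $\DD\cW_d$ is the
sheaf $\cW_d$ for $(E^*,\psi^{-1})$. So $\cW_d$ is perverse and $\Phi_d\in D^{\leq 0}$. By
Lemma \ref{descent}, $\cF_d\in D^{\leq 0}$ over $\Bun_n^{\geq s}$, and (1) follows.

The map $\delta$ induces $\cW_d\to\iota^!\cW_{d+n}[n]$. On applying
$\RHom(\Psi_\lambda,-[d])$ it becomes multiplication by the determinant,
$$\Hom(\Delta_\lambda,B_D)\to\Hom(\Delta_\lambda\otimes\det{}_{x_0},B_{D+n\cdot x_0}),$$
which is bijective by \eqref{matrix}. So it is an isomorphism. Dualizing this isomorphism
for $(E^*,\psi^{-1})$ gives (3).
\end{proof}

\section{The non-vanishing result} \label{nonvanishing}

\ssec{} \label{gamma}

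Let $\Lambda=\FF$ be a finite field. As $\cF_0=\Poinc$, we have compatible maps
$u_a=\delta^a:\Poinc\to t^{-a}\cF_{an}$, and their limit $u:\Poinc\to\cS_E$. The stack
$\cQ$ is a quotient of an affine space by a unipotent group. Hence $\coeff$ commutes with
direct limits and has bounded cohomological amplitude.

Let $\Psi_a=\iota^a_*\Psi$. For $\cG\in D(\Qb_1)$ put
$$\gamma_a(\cG)=\RHom(\nu_!\Psi_a,\cG[an])=\RHom(\Psi_a,\sW(\cG)[an]).$$
The first expression shows that $\gamma_a(\cG)$ depends only on the restriction of $\cG$
over $\Bun_n^{\geq a}$, and that $\gamma_a(\pi^\dagger\cS)=\coeff(t^{-a}\cS)$. The second
expression and Lemma \ref{Wd}(2) give $\gamma_a(\Phi_{an})=\FF$. The unit
$\Phi_{an}\to\pi^\dagger\cF_{an}$ takes a generator of this line to $u_a$.

\begin{prop} \label{nonzero}
For every $\FF$-local system $E$ of rank $n$, the map $u$ is non-zero.
\end{prop}

We will deduce this from the following theorem and lemma.

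\begin{thm}[\cite{FGV}, Sects.~3--6, and \cite{Ga}] \label{FGV}
For an irreducible $\overline{\mathbb Q}_\ell$-local system of rank $n$ and all large $a$,
the restriction of $\Phi_d$ over $\Bun_n^{\geq a}$ is a perverse sheaf that descends.
\end{thm}

\begin{lem} \label{lift}
After a finite extension of $\FF$, every $\FF$-local system lifts to the ring of integers
$\bO$ of a finite extension of ${\mathbb Q}_\ell$ in such a way that the generic fiber is
absolutely irreducible.
\end{lem}

\begin{proof}
Let $\Gamma$ be the fundamental group of a closed surface of genus $g$. Lifting $X$ to
characteristic $0$ gives a homomorphism $\Gamma\to\pi_1(X)$ with dense image. Each open
subgroup of $\pi_1(X)$ has the same pro-$\ell$ completion as its preimage in $\Gamma$
(\cite{SGA1}, Exp.~X). Let $\overline\rho$ be the given representation. A lift of
$\overline\rho|_\Gamma$ to $\bO$ maps the kernel of $\overline\rho|_\Gamma$ into a pro-$\ell$
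group, so it extends to $\pi_1(X)$. It is thus enough to lift the representation of $\Gamma$.

The scheme $R=\Hom(\Gamma,GL_n)$ over the Witt vectors of $\FF$ is cut out in $GL_n^{2g}$ by
$n^2-1$ equations, since a product of commutators lies in $SL_n$. By \cite{LS}, each geometric
fiber of $R$ has dimension $(2g-1)n^2+1$ and has only one component of that dimension. It follows
that no component of $R$ lies in the special fiber, and that $R$ is irreducible.

The absolutely irreducible representations in characteristic $0$ form an open subset
$R^\circ$. It is non-empty because $\Gamma$ surjects onto a free group of rank two, and so it is
dense. Its preimage in the spectrum of the completed local ring at $\overline\rho$ therefore meets
an integral closed subscheme of dimension one. The normalization of this subscheme is the required
$\on{Spec}\bO$.
\end{proof}

\ssec{Proof of Proposition \ref{nonzero}}

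It is enough to show that $u_a\neq 0$ for all large $a$. We may enlarge $\FF$, so choose a lift to
$\bO$ as in Lemma \ref{lift}. Work over $\Bun_n^{\geq a}$, in level $d=an$, with
$\bO$-coefficients. Consider the exact triangle
$$C\to\Phi_d\to\pi^\dagger\pi_\dagger\Phi_d$$
and the natural map $\Phi_d=\nu_!\cW_d\to\nu_*\cW_d$. Let $o\in\Hom(C,\nu_*\cW_d)$ be the composite.

By Lemmas \ref{descent} and \ref{Wd}(1), we have $C\otimes^L\FF\in D^{\leq 0}$ and
$\nu_*\cW_d\otimes^L\FF\in D^{\geq 0}$. So $\RHom(C,\nu_*\cW_d)\otimes^L\FF$ has no cohomology in
negative degrees. Consequently $\Hom(C,\nu_*\cW_d)$ is torsion-free.

Over $\overline{\mathbb Q}_\ell$, Theorem \ref{FGV} says that $\Phi_d$ is in the image of
$\pi^\dagger$. The unit is then split injective, and $C\to\Phi_d$ is zero. So $o$ is torsion, and
therefore $o=0$.

We have found a factorization
$$\Phi_d\to\pi^\dagger\cF_d\to\nu_*\cW_d$$
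of the natural map. Reduce it to $\FF$ and apply $\gamma_a$. By Theorem \ref{whit}(1) the composite
becomes an isomorphism. Hence $u_a\neq 0$. \qed

\section{Constant terms of eigensheaves} \label{constant}

\ssec{}

In this section $\Lambda=\FF$ is a finite field. The cone of $\nu_!\sW(\cG)\to\cG$ is the degenerate
part of the Fourier expansion of $\cG$. We show that for an eigensheaf it is negligible in any given
range of degrees.

\begin{prop} \label{expansion}
Let $\cS\in D^{\leq 0}(\Bun_n)$ be a Hecke eigensheaf, not necessarily constructible. For every $m$
there is an $a$ such that, over $\Bun_n^{\geq a}$, the cone of
$$\nu_!\sW(\pi^*\cS)\to\pi^*\cS$$
lies in $D^{\leq N-m}$.
\end{prop}

The proof takes up the rest of the section. Fix $0<i<n$, and put $j=n-i$ and $Z=Z_i(\pi^*\cS)$. By
Theorem \ref{whit}(2) it suffices to show that $Z\in D^{\leq N-m}$ over $\Bun_n^{\geq a}$. Indeed,
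$\nu_{i!}$ is right t-exact on $D^W(\Qb_i)$, and the direct image of $\tau^{>N-m}Z$ will vanish over
$\Bun_n^{\geq a}$.

The map ${\mathfrak q}:\cE_i\to\cB_i$ is a vector bundle stack of relative dimension
$$r=i\deg M''-j\deg M'+ij(g-1).$$
Write $Z|_{\cE_i}={\mathfrak q}^*\cC[r]$. We define $N$ on $\cB_i$ using the bundle $M'\oplus M''$, and
let $\cB_i^{\geq a}$ be the locus where $M''\in\Bun_j^{\geq a}$. An upper bound on perverse degrees can
be checked on strata. So our goal is to prove that
\begin{equation} \label{goal}
\cC\in D^{\leq N-m}\ \text{ on }\ \cB_i^{\geq a},\ \text{ for large } a.
\end{equation}

\ssec{}

We begin with a weaker bound:
\begin{equation} \label{apriori}
\cC\in D^{\leq N+sn}\ \text{ on }\ \cB_i^{\geq 0}.
\end{equation}
At a relevant point over $\cB_i^{\geq 0}$, every bundle with the same successive quotients lies in
$\Bun_n^{\geq 0}$. By Theorem \ref{whit}(3), we may therefore replace $\pi^*\cS$ by the extension by zero
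of its restriction over $\Bun_n^{\geq 0}$. This object lies in $D^{\leq N+sn}$, by the bound on the fibers
of $\pi$. Since $Z_i$ is right t-exact, \eqref{apriori} follows.

Polynomial representations $L$ of $GL_i\times GL_j$ act on $D(\cB_i)$ by functors $H'_L$, which integrate
over upper modifications of $M'$ and $M''$ at $x_0$. Tensor products go to composites, and short exact
sequences go to exact triangles.

\begin{lem} \label{filtration}
Let $U$ be a homogeneous polynomial representation of $GL_n$. Let $U_{u'}$ be the summand of
$U|_{GL_i\times GL_j}$ of degree $u'$ in the first factor. Then $\cC^{\oplus\dim U}$ has a finite filtration
whose graded pieces are the objects $H'_{U_{u'}}(\cC)$.
\end{lem}

\begin{proof}
The eigen-property and Theorem \ref{whit}(4) give $H'_U(Z)\simeq Z^{\oplus\dim U}$. Let us compute the left side
on $\cE_i$. For an upper modification $M\subset\widetilde M$, let $\widetilde M'$ be the saturation of $M'$ in
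$\widetilde M$, and put $\widetilde M''=\widetilde M/\widetilde M'$. Stratify the space of modifications by the
lengths $u'$ of $\widetilde M'/M'$ and $u''$ of $\widetilde M''/M''$.

On such a stratum, the pull-back of $Z$ is the pull-back of $\cC[r+iu''-ju']$ under
$(\widetilde M',\kappa,\widetilde M'')$. Integration of $\cT_U$ along the fibers of
$\widetilde M\mapsto(\widetilde M',\widetilde M'')$ gives $\cT_{U_{u'}}[ju'-iu'']$. This is the compatibility of
the Satake equivalence with restriction to a Levi subgroup (\cite{BR}, Sect.~15). The shifts cancel, and the
stratum contributes ${\mathfrak q}^*H'_{U_{u'}}(\cC)[r]$. Finally, ${\mathfrak q}^*$ is fully faithful.
\end{proof}

\ssec{}

For a homogeneous polynomial representation $L$ of $GL_i\times GL_j$, let $f(L)$ be the least integer $\geq 0$
such that
$$H'_L(\cC)\in D^{\leq N+sn+f(L)}\ \text{ on }\ \cB_i^{\geq 0}.$$
If $L$ has degree $u$, then $H'_L(\cC)$ is computed from $\cC$ on $\cB_i^{\geq 0}$ at a level higher by $u$. Both
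projections of the correspondence have fibers of dimension $\leq nu$, and the stalks of $\cT_L$ lie in degrees
$\leq 0$. So \eqref{apriori} gives
\begin{equation} \label{linear}
f(L)\leq(2n+1)\deg L.
\end{equation}

Let $\lambda\in{\mathbb Z}^n_{\geq 0}$ be dominant for $GL_i\times GL_j$, and let $L(\lambda)$ be the corresponding
simple module. For a power $q$ of $\ell$, let $L^{[q]}$ be the pull-back of $L$ under the homomorphism that raises
matrix entries to the power $q$. Write $|\lambda|$ for the Euclidean norm, and put $c_0=(2n+1)n^2$.

\begin{lem} \label{twist}
For all $\lambda$ and $q$ we have $f(L(\lambda)^{[q]})\leq|\lambda|^2+c_0q$.
\end{lem}

\begin{proof}
We use induction on the integer $|\lambda|^2$. If all entries of $\lambda$ are $\leq n$, the claim follows from
\eqref{linear}.

Otherwise, list the entries in decreasing order and append a zero. For some $b\leq n$, the $b$-th term exceeds the
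next one by at least $2$. Let $\omega\in\{0,1\}^n$ mark the positions of the $b$ largest entries, and put
$\lambda_0=\lambda-\omega$. Then $\lambda_0$ is dominant for $GL_i\times GL_j$, has non-negative entries, and satisfies
$|\lambda_0|<|\lambda|$. Its entries at the marked positions are still strictly larger than the others.

A weight of $L(\lambda_0)\otimes\wedge^bV$ has the form $\mu+\omega'$, where $\mu$ lies in the convex hull of the
$\Sigma_i\times\Sigma_j$-orbit of $\lambda_0$, and $\omega'$ is a permutation of $\omega$. We have
$|\mu|\leq|\lambda_0|$ and $(\mu,\omega')\leq(\lambda_0,\omega)$. So $|\mu+\omega'|\leq|\lambda|$, with equality only if
$(\mu,\omega')$ is the image of the pair $(\lambda_0,\omega)$ under an element of $\Sigma_i\times\Sigma_j$. It follows that
$L(\lambda)$ occurs exactly once in $L(\lambda_0)\otimes\wedge^bV$, and that every other composition factor $L(\lambda')$
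has $|\lambda'|<|\lambda|$.

Apply $H'_{L(\lambda_0)^{[q]}}$ to the filtration of Lemma \ref{filtration} for $U=(\wedge^bV)^{[q]}$, and refine it by
composition series. We obtain a filtration of a direct sum of copies of $H'_{L(\lambda_0)^{[q]}}(\cC)$. One graded piece
is $H'_{L(\lambda)^{[q]}}(\cC)$, and the others are of the form $H'_{L(\lambda')^{[q]}}(\cC)$.

If a finitely filtered object and all but one of its graded pieces lie in $D^{\leq h}$, then the remaining piece lies in
$D^{\leq h+1}$. Therefore
$$f(L(\lambda)^{[q]})\leq 1+\max_{|\lambda'|<|\lambda|}f(L(\lambda')^{[q]}),$$
and the induction is complete.
\end{proof}

\ssec{}

Put $c=c_0+1$, and let $\lambda$ have $i$ entries $0$ followed by $j$ entries $c$. Then $H'_{L(\lambda)^{[q]}}$ is the
pull-back under $M''\mapsto M''(qc\cdot x_0)$. This map identifies $\cB_i^{\geq 0}$ with $\cB_i^{\geq qc}$ and raises $N$ by
$jqc$. By Lemma \ref{twist}, on $\cB_i^{\geq qc}$ the complex $\cC$ lies in degrees at most
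$$(N-jqc)+sn+jc^2+c_0q\ \leq\ N+sn+nc^2-q.$$
Taking $q\geq m+sn+nc^2$ and $a=qc$ proves \eqref{goal}, and with it Proposition \ref{expansion}. \qed

\section{Proof of Theorem \ref{main}(1)} \label{end}

\ssec{}

Suppose first that $\Lambda=\FF$ is a finite field. Put $\cS=\cS_E$ and $A=\coeff(\cS)$. By Proposition \ref{nonzero},
$H^0(A)\neq 0$.

\begin{prop} \label{shintani}
In level $d\geq 0$ we have $\sW(\pi^*\cS[N])\simeq\cW_d\otimes A$.
\end{prop}

\begin{proof}
We first treat $\pi^\dagger$. The composite $\cF_d\otimes A\to\cK_d\star\cS\to\cS$ corresponds by adjunction to a map
\begin{equation} \label{shriek}
\cW_d\otimes A\to\sW(\pi^\dagger\cS).
\end{equation}
Apply $\RHom(\Psi_\lambda,-[d])$. By Lemma \ref{Wd}(2), the source becomes $(E^{\Delta_\lambda})^*\otimes A$. By Theorem
\ref{CS}, the target becomes
$$\RHom(\cT_{\Delta_\lambda}\star\Poinc,\cS)=\coeff(\cT_{\Delta_\lambda^*}\star\cS).$$
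By \eqref{matrix} and the definition of $\alpha$, the map between them is induced by the transpose of
$\alpha_{\Delta_\lambda}$. This transpose is the inverse of $\alpha_{\Delta_\lambda^*}$. So \eqref{shriek} is an isomorphism.

Now $t\cS\simeq\cS$, and $\pi^\dagger=\pi^*[N]$ over $\Bun_n^{\geq s}$. Hence $\pi^*\cS[N]$ and
$(\iota^s)^*\pi^\dagger\cS[-sn]$ are isomorphic over $\Bun_n^{\geq 0}$. By Theorem \ref{whit}(3), the functor $\sW$ depends only
on the restriction over $\Bun_n^{\geq 0}$. By Theorem \ref{whit}(4), it commutes with $\iota^*$. Therefore
$$\sW(\pi^*\cS[N])\simeq(\iota^s)^*\cW_{d+sn}[-sn]\otimes A,$$
and this is $\cW_d\otimes A$ by Lemma \ref{Wd}(3).
\end{proof}

\ssec{} \label{stable}

By Propositions \ref{expansion} and \ref{shintani}, for each $m\geq 0$ and all large $a$ there is an isomorphism over
$\Bun_n^{\geq a}$,
\begin{equation} \label{one}
\tau^{\geq -m}(\Phi_d\otimes A)\simeq\pi^\dagger\tau^{\geq -m}\cS.
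\end{equation}
Since $H^0(A)\neq 0$, the complex $\Phi_d$ is a direct summand of $\Phi_d\otimes A$. So $h^{-b}(\Phi_d)$ descends for $b\leq m$.
As $m$ is arbitrary and $N$ grows with $a$, Lemma \ref{descent} shows that, for all large $a$, the unit gives an isomorphism over
$\Bun_n^{\geq a}$,
\begin{equation} \label{second}
\tau^{\geq -m}\Phi_d\simeq\pi^\dagger\tau^{\geq -m}\cF_d.
\end{equation}

Apply $\gamma_a$ to \eqref{second} with $d=an$. The functor $\sW$ is t-exact and $\sW(\Phi_d)=\cW_d$ is perverse. So the left side gives
$\gamma_a(\Phi_d)=\FF$. By Sect.~\ref{gamma}, we conclude that
$$\coeff(\tau^{\geq -m}t^{-a}\cF_{an})=\FF\cdot u_a.$$
In the limit over $a$ we get $\coeff(\tau^{\geq -m}\cS)=\FF\cdot u$. Since $\coeff$ has bounded amplitude and $m$ is arbitrary, it follows
that
$$A=\FF\cdot u.$$

Now let $\cU$ be a quasi-compact open substack of $\Bun_n$ of level $d$, and fix $b$. Compare \eqref{one} and \eqref{second}, using $A=\FF$
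and $t\cS\simeq\cS$. For all large $a$, we find that $h^{-b}(\cS)|_\cU$ is isomorphic to $h^{-b}(t^{-a}\cF_{d+an})|_\cU$. In particular, it is
constructible, hence of finite length.

It is also the direct limit of these sheaves. So the canonical map from the $a$-th term is surjective for large $a$, and by comparing lengths it
is an isomorphism. Thus:

\medskip
\noindent $(*)$ \emph{For each $\cU$ and $m$, the transition maps of the system $\tau^{\geq -m}(t^{-a}\cF_{d+an})|_\cU$ are isomorphisms for all
large $a$.}

\ssec{}

Let $\Lambda$ be finite, with residue field $\FF$, and put $\overline E=E\otimes\FF$. A composition series of $\Lambda$ gives compatible finite
filtrations on $\cF_d$, on $\cS_E$, and on the map $u:\Lambda\to\coeff(\cS_E)$. Their graded pieces are the corresponding objects for $\overline E$.
Hence $\cS_E\in D_c^{\leq 0}(\Bun_n)$ and $u$ is an isomorphism. Also $(*)$ holds, in a range that depends only on $\overline E$. By Proposition
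\ref{eigen}, $\cS_E$ is a Hecke eigensheaf.

For complete $\Lambda$, these objects and their Hecke structures are compatible with reduction. They define $\cS_E\in D^{\leq 0}_c(\Bun_n)$, with
$\coeff(\cS_E)=\varprojlim\Lambda/{\mathfrak m}^h=\Lambda$. For a local field we apply this to a lattice in $E$ and invert the uniformizer. Every
representation of $GL_n$ over the field has a lattice, so we get a Hecke eigensheaf. Property $(*)$ persists, because its range is uniform. \qed

\section{Appendix: Proof of Theorems \ref{two} and \ref{main}(2)}

\ssec{}

We use the quotient categories $\widetilde D(S\times\Bun_n)$ of \cite{Ga} and \cite{G}, Sect.~4.4, with $\bF$-coefficients. Their hearts $\widetilde P$
are Serre quotients of the categories of perverse sheaves. They are compatible with operations along $S$, and the Hecke functors of all representations
are exact on them. These facts are established in \cite{G} for every $\ell$. We now normalize $H=H_V$ to be exact.

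As explained in Appendix A of \cite{G}, the proof of Theorem \ref{old} uses $\ell\neq 2$ only for the exactness of the functor
$$\on{Av}^1_E(\cF)=\on{pr}_!(E\otimes H(\cF)),\qquad \on{pr}:X\times\Bun_n\to\Bun_n.$$
So Theorem \ref{two} follows from the next proposition. Its proof adapts the symmetric group argument of \cite{Ga}, Sects.~2--3, with the element
$\sum\sigma$ in place of the projector onto the sign character.

\begin{prop}
Let $\ell=2$, and let $E$ be absolutely irreducible of rank $>n$. Then $\on{Av}^1_E$ is exact on $\widetilde D(\Bun_n)$.
\end{prop}

\begin{proof}
By duality it is enough to show that $R(\cF):=h^1(\on{Av}^1_E(\cF))$ is zero for every $\cF\in\widetilde P(\Bun_n)$.

On perverse sheaves with parameters, the functor $\cN\mapsto E^*[1]\boxtimes\cN$ is exact, fully faithful, and preserves simple objects. So its image is
closed under subquotients. Its left adjoint is $T=h^1\on{pr}_!(E\otimes-)$, and the unit of the adjunction is surjective. All this passes to $\widetilde P$.
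Over $X^{n+1}$, write $T_b$ for this functor in the $b$-th variable. It commutes with the exact Hecke functors in the other variables.

The object $H^{\boxtimes(n+1)}(\cF)$ is $\Sigma_{n+1}$-equivariant and is ULA over $X^{n+1}$. Its subquotients are again ULA (cf.\ \cite{Ga}, Sect.~3, and
\cite{HS}). So the shifted restriction to $(x_0,\dots,x_0)$ is exact on them. On this restriction $\Sigma_{n+1}$ acts through its action on $V^{\otimes(n+1)}$;
there are no signs in characteristic $2$. The element $\Theta_{n+1}=\sum_{\sigma\in\Sigma_{n+1}}\sigma$ acts on $V^{\otimes(n+1)}$ by zero, since each basis
tensor has a repeated index. Therefore:

\smallskip
\noindent $(**)$ \emph{$\Theta_{n+1}$ kills the restriction to $(x_0,\dots,x_0)$ of every equivariant quotient of $H^{\boxtimes(n+1)}(\cF)$.}
\smallskip

Applying all the $T_b$ gives the equivariant quotient $E^*[1]^{\boxtimes(n+1)}\boxtimes R^{n+1}(\cF)$. Since $\on{rk}E\geq n+1$, the regular representation is a
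direct summand of $(E^*_{x_0})^{\otimes(n+1)}$. So $(**)$ forces $R^{n+1}(\cF)=0$.

Suppose that $R(\cF)\neq 0$. After replacing $\cF$ by some $R^h(\cF)$, we may assume that $\cG=R(\cF)$ is non-zero and that $R(\cG)=0$. Let $\cN_b$ be the quotient
of $H^{\boxtimes(n+1)}(\cF)$ given by $T_b$. It is the product of $E^*[1]$ in the $b$-th variable with $H^{\boxtimes n}(\cG)$ in the others. Hence
$T_{b'}(\cN_b)=0$ for $b'\neq b$. On the other hand, $T_b$ is non-zero on every non-zero quotient of $\cN_b$. So no two of the $\cN_b$ have a common simple quotient.

It follows that $H^{\boxtimes(n+1)}(\cF)\to\bigoplus_b\cN_b$ is surjective. Indeed, a simple quotient of the cokernel would receive non-zero maps from at least two
summands.

Restrict to $(x_0,\dots,x_0)$. The component of $\Theta_{n+1}$ that maps $\cN_1$ to itself is $\Theta_n$, acting on $E^*_{x_0}\otimes H_{V^{\otimes n}}(\cG)|_{x_0}$. On
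$V^{\otimes n}$ the operator $\Theta_n$ factors as $V^{\otimes n}\twoheadrightarrow\det\hookrightarrow V^{\otimes n}$. By exactness of the Hecke functors, the image of
this component is $E^*_{x_0}\otimes H_{\det}(\cG)|_{x_0}$, which is non-zero. This contradicts $(**)$.
\end{proof}

\ssec{}

It remains to prove Theorem \ref{main}(2). Let $E$ be absolutely irreducible over a local field. We now have a cuspidal perverse eigensheaf $\cS'$, irreducible on each
component, in all cases: by \cite{FGV,Ga} in characteristic $0$, by \cite{G} in odd characteristic, and by Theorem \ref{two} in characteristic $2$. In each case $\cS'$ is
obtained by descent, so that $\Phi_d\simeq\pi^\dagger\cS'$ over $\Bun_n^{\geq a}$ for large $a$.

Hence $\cF_d=\pi_\dagger\pi^\dagger\cS'$ agrees there with $\cS'$ in degrees $>1-2N$. Since $t\cS'\simeq\cS'$, property $(*)$ shows that $\cS_E$ is perverse and is
isomorphic to $\cS'$ on every quasi-compact open substack. So it is irreducible on each component and $\cS_E\simeq\cS'$. In particular, it is cuspidal. \qed

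\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky,
{\em The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, {\em Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche and L.~Rider,
{\em An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. {\bf 6} (2019); arXiv:1806.06527.

\bibitem[BR]{BR} P.~Baumann and S.~Riche, {\em Notes on the geometric Satake equivalence}, in Lecture Notes in Math. {\bf 2221} (2018).

\bibitem[DJ]{DJ} A.~J.~de Jong, {\em A conjecture on arithmetic fundamental groups}, Israel J. Math. {\bf 121} (2001).

\bibitem[Ek]{Ek} T.~Ekedahl, {\em On the adic formalism}, The Grothendieck Festschrift, Vol.~II (1990).

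\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\em On the geometric Langlands conjecture}, J. Amer. Math. Soc. {\bf 15} (2002), 367--417.

\bibitem[FGV2]{FGV2} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\em Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. {\bf 153} (2001), 699--748.

\bibitem[G]{G} D.~Gaitsgory, {\em On de Jong's conjecture}, Israel J. Math. {\bf 157} (2007), 155--191. Numbering as in arXiv:math/0402184.

\bibitem[Ga]{Ga} D.~Gaitsgory, {\em On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. {\bf 160} (2004), 617--682.

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, {\em Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[HS]{HS} D.~Hansen and P.~Scholze, {\em Relative perversity}, Comm. Amer. Math. Soc. {\bf 3} (2023).

\bibitem[Ja]{Ja} J.~C.~Jantzen, {\em Representations of algebraic groups}, 2nd ed., Amer. Math. Soc. (2003).

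\bibitem[LS]{LS} M.~Liebeck and A.~Shalev, {\em Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. {\bf 159} (2005), 317--367.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, {\em Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. {\bf 166} (2007), 95--143.

\bibitem[OAI]{OAI} OpenAI, {\em The restricted geometric Langlands equivalence in positive characteristic}, preprint (2026), github.com/openai/math.

\bibitem[SGA1]{SGA1} A.~Grothendieck, {\em Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224} (1971).

\end{thebibliography}

\end{document}
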